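\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[A classification of quasi-isometric embeddings]{A classification of quasi-isometric embeddings between Heintze groups with abelian nilradical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when one negatively curved group $\R^n\rtimes_A\R$ embeds quasi-isometrically into another, $\R^m\rtimes_B\R$. No restriction is placed on the dimensions, the eigenvalues or the Jordan blocks. We first characterize the existence of a bi-Lipschitz embedding between the anisotropic spaces $(\R^n,\rho_A)$ and $(\R^m,\rho_B)$ that appear at infinity. The criterion consists of one strict trace inequality for each eigenvalue at which the Jordan blocks of $A$ do not fit into those of $B$. We then show that a quasi-isometric embedding exists if and only if some positive multiple of $A$ satisfies this criterion. This extends Xie's classification from quasi-isometries to embeddings. In particular, we find the largest real hyperbolic space that embeds into a given group of this class.
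\end{abstract}

\section{Introduction}

Let $A$ be a real $n\times n$ matrix whose eigenvalues have positive real parts. The group $G_A=\R^n\rtimes_A\R$ carries a left-invariant metric of negative curvature \cite{Hei}. These groups are the Heintze groups with abelian nilradical, and $A=I_n$ gives real hyperbolic space $\mathbb H^{n+1}$. After removal of one point, the boundary of $G_A$ is the space $X_A=(\R^n,\rho_A)$, where $\rho_A$ is a quasi-norm that is homogeneous under the dilations $e^{uA}$. The same spaces underlie anisotropic harmonic analysis \cite{Bow}.

It is well understood when two matrices define the same geometry. Equivalence of the quasi-norms was studied by Bownik \cite{Bow} and characterized by Cheshmavar and F\"uhr \cite{CF}. Farb and Mosher \cite{FM} showed that the Jordan form controls height-respecting quasi-isometries. Following the diagonal case \cite{SX}, Xie \cite{Xie} proved that $G_A$ and $G_B$ are quasi-isometric precisely when $A$ and a multiple of $B$ have the same real part Jordan form.

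Much less is known about embeddings. There are rigidity theorems for higher rank symmetric spaces \cite{FW} and a classification for solvable Baumslag--Solitar groups \cite{Nai}. For the groups $G_A$, dimension, conformal dimension \cite{Pan} and Poincar\'e profiles \cite{HMT,HM} provide obstructions. The classical constructions concern isotropic targets: Assouad \cite{Ass} embeds snowflakes of doubling spaces into Euclidean spaces, and David and Toro \cite{DT} embed $(\R^n,|x-y|^\alpha)$ into $\R^{n+1}$ for $\alpha$ close to $1$. We know of no earlier necessary and sufficient condition for $G_A$ to embed into $G_B$, even for diagonal matrices.

This paper provides such a condition. One may assume that all eigenvalues are real. Let $\tr A_{<t}$ be the sum of the eigenvalues of $A$ below $t$, with multiplicity. If $\lambda_1\ge\lambda_2\ge\dots$ and $\mu_1\ge\mu_2\ge\dots$ are the sizes of the Jordan blocks of $A$ and $B$ for the eigenvalue $t$, padded with zeros, put $\df_t(A,B)=\sum_i\max(\lambda_i-\mu_i,0)$. We show that $X_A$ has a bi-Lipschitz embedding into $X_B$ if and only if
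\begin{equation}\label{crit}
 \tr A_{<t}+t\,\df_t(A,B)<\tr B_{<t}\qquad\text{whenever }\df_t(A,B)>0 .
\end{equation}
Moreover, $G_A$ embeds quasi-isometrically into $G_B$ if and only if $(sA,B)$ satisfies \eqref{crit} for some $s>0$. These are Theorems \ref{thm:bilip} and \ref{thm:qi}.

\subsection{Overview of the paper}
Section \ref{sec:prelim} fixes notation and recalls the passage from $G_A$ to its boundary. Section \ref{sec:obstr} proves that the conditions are necessary. Its first step is a differentiation lemma that takes account of Jordan blocks. The lemma uses an observation from \cite{CF}: for two dilation groups with the same single eigenvalue, the relevant matrix products are polynomial in the logarithm of the scale, and so they are constant once they are bounded.

The next two sections prepare the construction of embeddings, in which several coordinates of the source have to share one spare coordinate of the target. Section \ref{sec:fibres} measures how much of the spare coordinate has been used, by means of the fibres of the other coordinates. These fibres are made small by a random perturbation. Here we use the Lov\'asz local lemma, as Naor and Neiman \cite{NN} did for Assouad's theorem, and a moment estimate modelled on Berman's local nondeterminism \cite{Ber}. Section \ref{sec:corr} folds all sheets of a fibre simultaneously. It combines sums over scales as in \cite{Ass} with corrugations in the manner of Nash and Kuiper \cite{Nash,Kui}.

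Section \ref{sec:char} assembles the embeddings and proves the two theorems. It ends with the case of real hyperbolic spaces, some examples, and a finite procedure for deciding embeddability.

\section{Anisotropic spaces and Heintze groups}\label{sec:prelim}

All vector spaces are real and finite-dimensional, and $|\cdot|$ denotes a Euclidean norm. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$.

\begin{definition}
A {\bf generator} on $V$ is a linear map $A:V\to V$ whose eigenvalues are real and positive. Put $r^A=e^{(\ln r)A}$. An {\bf $A$-homogeneous quasi-norm} is a continuous even function $\rho_A:V\to[0,\infty)$ that vanishes only at $0$ and satisfies $\rho_A(r^Ax)=r\rho_A(x)$. The {\bf anisotropic space} $X_A$ is $V$ with the distance $\rho_A(x-y)$. We write $\R_b$ for the line with the distance $|x-y|^{1/b}$.
\end{definition}

Unless stated otherwise, $A$ and $B$ are generators on nonzero spaces $V$ and $W$. Balls, diameters and the word Lipschitz refer to the anisotropic distances. We drop the index of $\rho$ when the space is clear.

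\begin{remark}\label{rem:basic}
\begin{enumerate}
\item[(a)] Any two $A$-homogeneous quasi-norms are equivalent. A ball of radius $r$ has measure $Cr^{\tr A}$. If the eigenvalues lie in $(a_-,a_+)$, then
\begin{equation}\label{euclid}
 \rho_A(x)^{a_+}\lesssim|x|\lesssim\rho_A(x)^{a_-}\qquad\text{on bounded sets}.
\end{equation}
Invariant subspaces and quotients carry the induced generators, and products carry the maximum of the quasi-norms. An {\bf intertwiner}, that is, a linear map $T$ with $TA=BT$, is Lipschitz. It is bi-Lipschitz if it is injective.
\item[(b)] The function $\rho_A^{1/s}$ is $sA$-homogeneous. If all eigenvalues exceed $1$, choose an inner product with $\langle Ax,x\rangle\ge|x|^2$ and define $\rho_A$ by $|\rho_A(x)^{-A}x|=1$. Then $\|r^A\|\le r$ for $r\le1$, which gives the triangle inequality. Multiplying $A$ and $B$ by a common factor affects none of our statements. \emph{In all proofs we therefore assume that the eigenvalues exceed $1$ and that the distances are metrics.}
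\item[(c)] Real eigenvalues are no restriction. Removing the imaginary part of the semisimple part of $A$ changes $r^A$ by commuting factors from a compact group. This preserves $\rho_A$ up to equivalence and $G_A$ up to quasi-isometry \cite{FM,Xie}. Likewise, by the normal form of \cite{CF}, the quasi-norm of any expansive matrix is equivalent to one of the $\rho_A$. Our results thus cover those quasi-norms as well.
\end{enumerate}
\end{remark}

Let $V_t$ be the generalized eigenspace of $A$ for $t$. The spaces $V_{<t}$, $V_{\le t}$, $V_{>t}$, $V_{\ge t}$ are the corresponding sums, and $A_{<t}$, $A_{\le t}$ are the restrictions of $A$. We use the same notation for $B$.

\begin{definition}
The {\bf defect} $\df_t(A,B)$ is the least dimension of the kernel of an intertwiner $V_t\to W_t$. We write $A\preceq B$ if \eqref{crit} holds.
\end{definition}

This agrees with the formula in the introduction. Indeed, the Jordan types of the invariant subspaces of a nilpotent map of type $\lambda$ are exactly the partitions contained in $\lambda$, and the same holds for quotients. So the largest rank of an intertwiner is $\sum_i\min(\lambda_i,\mu_i)$.

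\begin{lemma}\label{lem:flag}
A Lipschitz map $X_A\to X_B$ sends cosets of $V_{<t}$ into cosets of $W_{<t}$, and cosets of $V_{\le t}$ into cosets of $W_{\le t}$.
\end{lemma}
\begin{proof}
By \eqref{euclid}, the $W_{\ge t}$-component is locally H\"older of Euclidean exponent greater than $1$ on each coset of $V_{<t}$. Hence it is constant there. For the second assertion, increase $t$ slightly.
\end{proof}

An injective continuous map $f$ is {\bf $\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $\rho(x-y)\le u\rho(x-z)$ implies $\rho(f(x)-f(y))\le\eta(u)\rho(f(x)-f(z))$. For such $f:X_A\to X_B$ let
\[
 d_f(x,r)=\sup\{\rho(f(y)-f(x)):\rho(y-x)\le r\}.
\]
Then $d_f(x,r)\asymp\rho(f(y)-f(x))$ whenever $\rho(y-x)\asymp r$. Families of $\eta$-quasisymmetric maps with $f(0)=0$ and $d_f(0,1)\asymp1$ are precompact, their limits are quasisymmetric, and preimages of bounded sets are uniformly bounded \cite[Chapter 10]{Hn}. By invariance of domain, $f$ can exist only if $\dim V\le\dim W$. In case of equality $f$ is open and proper, hence onto.

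The {\bf rescalings} of a Lipschitz map $f:X_A\to X_B$ are the maps
\[
 f_{x,r}(y)=r^{-B}\bigl(f(x+r^Ay)-f(x)\bigr).
\]
They have the same Lipschitz or bi-Lipschitz constants as $f$, and they form a precompact family for locally uniform convergence.

\begin{lemma}\label{lem:boundary}
If $G_A$ embeds quasi-isometrically into $G_B$, then $X_A$ embeds quasisymmetrically into $X_B$. If $X_{sA}$ has a bi-Lipschitz embedding into $X_B$ for some $s>0$, then $G_A$ embeds quasi-isometrically into $G_B$.
\end{lemma}
\begin{proof}
Give $G_A=V\times\R$ the left-invariant length element $|du|+|e^{-uA}dx|$. Minimizing over the greatest height reached by a path gives
\[
 d\bigl((x,u),(x',u')\bigr)=2\max\{u,u',\ln\rho_A(x-x')\}-u-u'+O(1).
\]
So a bi-Lipschitz embedding $f:X_{sA}\to X_B$ gives the quasi-isometric embedding $(x,u)\mapsto(f(x),u)$ of $G_{sA}\cong G_A$.

The formula also shows that a visual metric on $\partial G_A=V\cup\{\infty\}$ is comparable to a power of $\rho_A$ on bounded subsets of $V$. A quasi-isometric embedding of geodesic hyperbolic spaces induces a quasisymmetric embedding of their boundaries \cite[Section 5.2]{BuS}. Restrict it to a closed ball of $V$ whose image avoids $\infty$. Dilating about the centre, normalizing and passing to a limit gives a quasisymmetric embedding of all of $X_A$.
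\end{proof}

\section{Obstructions to embeddings}\label{sec:obstr}

We begin with the differentiation lemma.

\begin{lemma}\label{lem:diff}
Suppose that $A$ and $B$ have the same single eigenvalue, and let $f:X_A\to X_B$ be Lipschitz. Then some limit of rescalings of $f$ is an intertwiner.
\end{lemma}
\begin{proof}
The closure $\mathcal F$ of the set of rescalings is compact and invariant under rescaling, and its members have uniform polynomial growth. Choose an inner product with $A+A^*>0$. Let $\gamma_r$ be the centred Gaussian measure with covariance $r^A(r^A)^*$. This covariance is strictly increasing in $r$. So for $r<R$ we have $\gamma_R=\gamma_r*\gamma_{r,R}$ with a nondegenerate Gaussian $\gamma_{r,R}$.

For $g\in\mathcal F$ put $M_r(g)=D(g*\gamma_r)(0)$. This depends continuously on $g$, and
\begin{equation}\label{eq:M}
 M_R(g)=\int M_r(g_{x,1})\,d\gamma_{r,R}(x),\qquad M_r(g)=r^BM_1(g_{0,r})r^{-A}.
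\end{equation}
Let $S(r)=\max_{g\in\mathcal F}|M_r(g)|$, in the Hilbert--Schmidt norm. By the first identity, $S$ is nonincreasing. By the second, $S(r)$ is the maximum of $|r^BMr^{-A}|$ over $M\in M_1(\mathcal F)$. The entries of $r^BMr^{-A}$ are polynomials in $\ln r$. They are bounded for $r\ge1$, hence constant. Thus every such $M$ is an intertwiner, and $S$ is constant.

Choose $g$ with $|M_1(g)|=S(1)$, and let $r<1$. By \eqref{eq:M}, $M_1(g)$ is an average of the matrices $D(g*\gamma_r)(x)$, which have norm at most $S(1)$. Strict convexity of the norm forces all of them to equal $M_1(g)$. Letting $r\to0$ gives $g=M_1(g)$.
\end{proof}

The strict inequality in \eqref{crit} comes from porosity.

\begin{lemma}\label{lem:pack}
Let $\dim V<\dim W$. For each $\eta$ there are $\beta\in(0,\tr B)$ and $C$ such that every $\eta$-quasisymmetric $f:X_A\to X_B$ satisfies
\[
 \int_{\rho(x-x_0)\le1}d_f(x,r)^\beta\,dx\le Cr^{\tr A}d_f(x_0,1)^\beta\qquad(x_0\in V,\ 0<r\le1).
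\]
\end{lemma}
\begin{proof}
There is $\kappa\in(0,1)$, depending only on $A,B,\eta$, such that every ball of radius $R$ centred on $f(V)$ contains a point at distance at least $\kappa R$ from $f(V)$. Otherwise normalization and compactness would give a quasisymmetric map whose image contains a ball, contrary to invariance of domain.

Next we use the standard volume argument for porous sets, cf.\ \cite[Lemma 3.12]{BHR}. Let $E\subset f(V)$ have diameter at most $R$, and let $m(r)$ be the measure of its $r$-neighbourhood. Take a maximal $2r$-separated subset of $E$. Near each of its points there is a ball of radius $\kappa r/4$ that lies in the $r$-neighbourhood of $E$ and misses the $\kappa r/4$-neighbourhood. These balls are disjoint and have total measure $\gtrsim m(r)$. Hence $m(\kappa r/4)\le(1-c)m(r)$ for some $c>0$. By iteration there is $\beta'\in(0,\tr B)$ such that $2^{-j}R$-separated subsets of $E$ have $\lesssim2^{j\beta'}$ points.

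Now take a maximal $r$-separated subset $S$ of the unit ball about $x_0$, and put $R=d_f(x_0,1)$. For distinct $x,x'\in S$ we have $d_f(x,r)\lesssim\rho(f(x)-f(x'))\lesssim R$. So $\lesssim2^{j\beta'}$ points of $S$ have $d_f(x,r)\asymp2^{-j}R$. For $\beta\in(\beta',\tr B)$ this gives $\sum_{x\in S}d_f(x,r)^\beta\lesssim R^\beta$. Finally, $d_f(y,r)\lesssim d_f(x,r)$ when $\rho(y-x)\le r$.
\end{proof}

\begin{proposition}\label{prop:nec}
If there is a bi-Lipschitz embedding $f:X_A\to X_B$, then $A\preceq B$.
\end{proposition}
\begin{proof}
Let $\df_t(A,B)>0$. Apply Lemma \ref{lem:diff} to the $W_t$-component of $f|_{V_t}$. After replacing $f$ by a limit of rescalings, we may assume that $f(0)=0$ and that this component is an intertwiner $T$. (If $W_t=0$, then $T=0$.) By Lemma \ref{lem:flag}, $f$ maps $U=V_{<t}\oplus\ker T$ into $W_{<t}$.

If $\dim U=\dim W_{<t}$, then $f:U\to W_{<t}$ is onto. Lemma \ref{lem:flag}, applied to the inverse, gives $U=V_{<t}$, which is false. So $\dim U<\dim W_{<t}$. We apply Lemma \ref{lem:pack} to $f|_U$, for which $d_f(x,r)\asymp r$, and obtain
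\[
 \tr A_{<t}+t\,\df_t(A,B)\le\tr(A|_U)\le\beta<\tr B_{<t}.\qedhere
\]
\end{proof}

For quasisymmetric maps we use one outside result, \cite[Theorem 1.1]{Xie}: if there is a quasisymmetric \emph{homeomorphism} $X_A\to X_B$, then $B$ is similar to $sA$ for some $s>0$.

\begin{proposition}\label{prop:qs}
If there is a quasisymmetric embedding $f:X_A\to X_B$, then $sA\preceq B$ for some $s>0$.
\end{proposition}
\begin{proof}
For an eigenvalue $t$ of $A$, let $\tau(t)$ be the least eigenvalue $\tau$ of $B$ such that $f$ maps every coset of $V_{\le t}$ into a coset of $W_{\le\tau}$. The function $\tau$ is nondecreasing. Put $\alpha(t)=\tr A_{\le t}$.

\emph{Case 1: $\dim V_{\le t}=\dim W_{\le\tau(t)}$ for some $t$.} Then $f$ maps each coset of $U=V_{\le t}$ onto a coset of $W_{\le\tau(t)}$. If $U=V$, Xie's theorem applies and all defects of $(sA,B)$ vanish.

Otherwise, given $r$, choose $e\in V_{>t}$ with $\rho(e)=r$. By quasisymmetry, $d_f(x,r)$ is comparable to the distance from $f(x)$ to $f(x+e+U)$. This is the distance between two parallel cosets. So, up to constants, $d_f(x,r)$ depends only on $r$ and $x+U$. Take a maximal $r$-separated set in the ball of radius $R\ge r$ about $x$ in $x+U$. Its image is separated at the scale $d_f(x,r)$ and lies in a ball of radius $d_f(x,R)$. Since $f$ is onto the coset, the image is also dense, at that scale, in a ball of comparable radius. Counting points gives
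\[
 (R/r)^{\alpha(t)}\asymp\bigl(d_f(x,R)/d_f(x,r)\bigr)^{\tr B_{\le\tau(t)}}.
\]
Since $d_f(x,R)\asymp d_f(0,R)$ for large $R$, we get $d_f(x,r)\asymp r^{1/s}$ uniformly in $x$ and $r$, where $s=\tr B_{\le\tau(t)}/\alpha(t)$. Thus $f:X_{sA}\to X_B$ is bi-Lipschitz, and Proposition \ref{prop:nec} applies.

\emph{Case 2: $\dim V_{\le t}<\dim W_{\le\tau(t)}$ for all $t$.} Lemma \ref{lem:pack} applies uniformly to the cosets of $V_{\le t}$, with an exponent $\beta(t)<\tr B_{\le\tau(t)}$. We may enlarge it so that $\beta(t)\ge\tau(t)$. Let $s=\tau(t_0)/t_0$ be the largest of the ratios $\tau(t)/t$, and put $\tau_0=\tau(t_0)$. We claim that
\begin{equation}\label{eq:claim}
 s\alpha(t)\le\beta(t)\qquad\text{for all }t .
\end{equation}

Let $g$ be the $W_{\tau_0}$-component of $f$. It is nonconstant on some coset of $V_{\le t_0}$. Fix $t$, write $\alpha=\alpha(t)$ and $\beta=\beta(t)$, and let $0<\theta<\tau_0$. Let $\Omega\subset V$ be compact, and let $e\in V_{\le t_0}$ with $\rho(e)=r\le1$. By \eqref{euclid}, $|g(x+e)-g(x)|\lesssim d_f(x,r)^\theta$ on bounded sets. We show that
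\begin{equation}\label{eq:L1}
 \int_\Omega|g(x+e)-g(x)|\,dx\lesssim r^{\alpha\theta/\beta}.
\end{equation}
If $t\ge t_0$, then $\theta<\beta$, and \eqref{eq:L1} follows from Lemma \ref{lem:pack}, Fubini's theorem and H\"older's inequality. If $t<t_0$, then $\tau(t)\le st<\tau_0$, so $g$ is constant on the cosets of $V_{\le t}$. By Lemma \ref{lem:pack}, for each $x\in\Omega$ there is $x'\in x+V_{\le t}$ with $\rho(x'-x)\le1$ and $d_f(x',r)\lesssim r^{\alpha/\beta}$. Since $g(x+e)-g(x)=g(x'+e)-g(x')$, we obtain \eqref{eq:L1} again.

If \eqref{eq:claim} failed, we could choose $\theta$ with $\alpha\theta/\beta>t_0$. By \eqref{euclid}, the right side of \eqref{eq:L1} would be $o(|e|)$. All distributional derivatives of $g$ along $V_{\le t_0}$ would then vanish, a contradiction.

Thus $s\alpha(t)<\tr B_{\le\tau(t)}$ and $\tau(t)\le st$ for all $t$. For $s'$ slightly larger than $s$ we get $s'\alpha(t)<\tr B_{<s't}$. This implies $s'A\preceq B$.
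\end{proof}

\section{Fibres of Lipschitz maps}\label{sec:fibres}

In this section $X$ and $Y$ are anisotropic spaces.

\begin{definition}
A Lipschitz map $h:X\to Y$ has {\bf fibre dimension at most $\sigma$} if, for all $0<r\le R$, every $r$-separated set $S$ with $\diam S\le R$ and $\diam h(S)\le r$ has $\lesssim(R/r)^\sigma$ points.
\end{definition}

\begin{remark}\label{rem:small}
\begin{enumerate}
\item[(a)] The spaces are doubling, so constant factors in the three conditions on $S$ are irrelevant.
\item[(b)] Let $U\subset V$ be invariant and let $\pi:V\to V/U$ be the quotient map. If $h$ on $V/U$ has fibre dimension at most $\sigma$, then $h\circ\pi$ has fibre dimension at most $\sigma+\tr(A|_U)$. Indeed, by Fubini's theorem, the preimage of an $r$-ball meets an $R$-ball in measure $\lesssim r^{\tr A}(R/r)^{\tr(A|_U)}$.
\item[(c)] Suppose that a map $f$ satisfies bi-Lipschitz bounds or fibre dimension bounds {\bf at small scales}, that is, for distances below some $r_0$. Then a limit of $f_{0,r}$ as $r\to0$ satisfies them at all scales. This limit leaves intertwiners unchanged, and it preserves constancy along invariant subspaces.
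\end{enumerate}
\end{remark}

Our first lemma says that a generic new coordinate of exponent $b$ lowers the fibre dimension by almost $b$.

\begin{lemma}\label{lem:generic}
Assume that all eigenvalues of $X=X_A$ exceed $b$. Let $u:X\to\R_b$ be Lipschitz, and let $h:X\to Y$ have fibre dimension at most $\sigma$, where $\sigma>b$. For every $\epsilon>0$ there is $w:X\to\R$ with $|w(x)-w(y)|\le\epsilon\rho(x-y)^b$ such that $(u+w,h):X\to\R_b\times Y$ has fibre dimension at most $\sigma-b+\epsilon$ at small scales.
\end{lemma}
\begin{proof}
Let $Z_k$ be a maximal $2^{-k}$-separated subset of $X$. Let $\phi$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. Put
\[
 w(x)=\kappa\sum_{k\ge0}\sum_{z\in Z_k}2^{-kb}\xi_{k,z}\,\phi\bigl(2^{kA}(x-z)\bigr),\qquad\xi_{k,z}\in[0,1].
\]
By \eqref{euclid}, level $k$ changes by $\lesssim\kappa2^{-kb}\min\{1,(2^k\rho)^\theta\}$ over a distance $\rho$, for some $\theta>b$. So we can fix $\kappa>0$ such that the bound on $w$ holds for all choices of the coefficients.

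We choose the coefficients in consecutive blocks of $J$ levels. Constants below do not depend on $J$. Suppose that the levels $k<lJ$ have been chosen, and put $R=2^{-lJ}$ and $r=2^{-J}R$. Let the coefficients with $lJ\le k<(l+1)J$ be independent and uniformly distributed. Let $u_l$ be the sum of $u$ and the levels $k<(l+1)J$ of $w$. For $z\in Z_{(l+1)J}$ define
\begin{align*}
 S_z&=\{x\in Z_{(l+1)J}:\rho(x-z)\le R,\ \rho(h(x)-h(z))\le r\},\\
 N_z&=\#\{x\in S_z:|u_l(x)-u_l(z)|<r^b\}.
\end{align*}

Let $x_0=z$ and $x_1,\dots,x_n\in S_z$, and put $d_n=\min_{i<n}\rho(x_n-x_i)$. If $d_n>8r$, the level $k$ with $3\cdot2^{-k}<d_n\le6\cdot2^{-k}$ belongs to the current block. One of its bumps equals $1$ at $x_n$ and vanishes at $x_0,\dots,x_{n-1}$. Conditionally on all other coefficients, $x_n$ is therefore counted in $N_z$ with probability $\lesssim(r/(r+d_n))^b$. For $d_n\le8r$ this bound is trivial. By the hypothesis on $h$, its sum over $x_n\in S_z$ is $\lesssim n2^{J(\sigma-b)}$. Induction gives $\mathbb E N_z^n\le C_n2^{nJ(\sigma-b)}$, and hence
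\[
 \mathbb P\bigl(N_z>2^{J(\sigma-b+\epsilon/2)}\bigr)\le C_n2^{-nJ\epsilon/2}.
\]

Each of these events shares variables with $\lesssim2^{J\tr A}$ others. Take $n>2\tr A/\epsilon$ and then $J$ large. The local lemma \cite[Chapter 5]{AS} says that finitely many events of probability at most $p$, each independent of all but $D$ others, can be avoided simultaneously if $ep(D+1)\le1$. Our events are open, so by compactness all of them can be avoided. Fix such coefficients and go on to the next block.

The final function $u+w$ differs from $u_l$ by $\lesssim r^b$. Let $S$ be $r$-separated, with diameter at most $R$, and let its image under $(u+w,h)$ have diameter at most $r$. Move the points of $S$ to nearest points of $Z_{(l+1)J}$. The resulting set splits into boundedly many parts, each of which is counted by some $N_z$. Thus $\#S\le C2^{J(\sigma-b+\epsilon/2)}\le2^{J(\sigma-b+\epsilon)}$ for large $J$. Multiplying these bounds over consecutive blocks proves the lemma.
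\end{proof}

If one real coordinate $v$ separates the fibres of $h$, then it orders them. The next lemma uses this order to label the sheets of a fibre between two given scales.

\begin{lemma}\label{lem:labels}
Let $(v,h):X\to\R_c\times Y$ be a bi-Lipschitz embedding, and let $h$ have fibre dimension at most $\sigma<c$. Let $\theta>0$ be smaller than all eigenvalues of $Y$. There is $C_0$ such that for all $0<r\le R$ there is $p:X\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] $|p(x)-p(x')|\le C_0(\rho(x-x')/r)^\theta$ for all $x,x'$.
\item[(b)] Suppose that $v(x)\le v(x')$, $\rho(x-x')\le R$ and $\rho(h(x)-h(x'))\le r/C_0$. Then there is $p^*\in[p(x),1]$ with
\[
 |p(x')-p^*|\le C_0\bigl(\rho(h(x)-h(x'))/r\bigr)^\theta .
\]
Moreover, $p^*=p(x)$ if $\rho(x-x')\le r/C_0$, and $p^*\ge p(x)+C_0^{-1}(r/R)^\sigma$ if $\rho(x-x')\ge r$.
\end{enumerate}
\end{lemma}
\begin{proof}
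An \emph{$r$-chain} is a finite sequence with steps at most $r$. We first find $\Lambda$, independent of $r$, such that an $r$-chain whose $h$-image has diameter at most $r$ has diameter at most $\Lambda r$. Suppose that such a chain has larger diameter, and stop it when it first leaves the ball of radius $\Lambda r/2$ about its initial point. If $\Lambda$ is large, $v$ changes by $\gtrsim(\Lambda r)^c$ along the chain, in steps $\lesssim r^c$. The stopped chain is covered by $\lesssim\Lambda^\sigma$ balls of radius $r$, so this change is $\lesssim\Lambda^\sigma r^c$. This is impossible for large $\Lambda$.

Put $r'=r/C_1$, with $C_1$ to be chosen. By dilating a smooth periodic partition of unity on $Y$, we get a partition of unity $(\chi_\alpha)$ of bounded overlap. We may take $\chi_\alpha$ supported in a ball of radius $r'/4$, with $|\chi_\alpha(y)-\chi_\alpha(y')|\lesssim(\rho(y-y')/r')^\theta$. Let $E_\alpha$ be the preimage under $h$ of the concentric ball of radius $r'/2$. Divide $E_\alpha$ into the classes of points that can be joined by $R$-chains in $E_\alpha$. Each class $Q$ has diameter at most $\Lambda R$.

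Let $\Lambda_0$ be the Lipschitz constant of $v$, and put $\ell=(\Lambda_0r')^c$. A \emph{gap} of $Q$ is a bounded component of $\R\setminus\overline{v(Q)}$ of length greater than $\ell$. Points of $Q$ on different sides of a gap are more than $r'$ apart. So $Q$ has at most $M=C(R/r)^\sigma$ gaps, where $C$ depends on $C_1$. For $x\in Q$ let $p_\alpha(x)$ be the number of gaps below $v(x)$, divided by $M$. Put $p_\alpha=0$ outside $E_\alpha$, and define
\[
 p(x)=\sum_\alpha\chi_\alpha(h(x))p_\alpha(x),\qquad p^*=\sum_\alpha\chi_\alpha(h(x))p_\alpha(x').
\]

Let $x,x'$ be as in (b), with $C_0\ge4C_1$. The bound on $|p(x')-p^*|$ follows from the bound on the $\chi_\alpha$. If $\chi_\alpha(h(x))>0$, then $x$ and $x'$ lie in the same class $Q$ of $E_\alpha$. Hence $p_\alpha(x)\le p_\alpha(x')$, with equality if $\rho(x-x')\le r'$. Conversely, if equality holds, then $x$ and $x'$ are joined in $Q$ by a sequence along which $v$ has steps at most $2\ell$. This is a $C_2r'$-chain, with $C_2\ge1$ independent of $C_1$. So $\rho(x-x')\le\Lambda C_2r'<r$, if we choose $C_1>\Lambda C_2$. This proves (b). Part (a) follows from (b) when $\rho(x-x')$ is a small multiple of $r$, and is trivial otherwise.
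\end{proof}

As a first application, the exponent of the separating coordinate can be changed.

\begin{corollary}\label{cor:room}
In the situation of Lemma \ref{lem:labels}, let $\sigma<c'<\theta$. Then there is $v'$ such that $(v',h):X\to\R_{c'}\times Y$ is bi-Lipschitz at small scales.
\end{corollary}
\begin{proof}
Let $r_j=L^{-j}$, and let $p_j$ be the function of the lemma for $(r,R)=(r_{j+1},r_j)$. Put $v'=\sum_{j\ge0}r_j^{c'}p_j$. This is Lipschitz by (a). Let $r_{k+1}<\rho=\rho(x-x')\le r_k$ and $v(x)\le v(x')$. We need only consider pairs with $\rho(h(x)-h(x'))\le\kappa\rho$, where $\kappa$ is small in terms of $L$. Applying (b) for $j\le k$ gives
\[
 v'(x')-v'(x)\ge r_k^{c'}\bigl(C_0^{-1}L^{-\sigma}-2L^{-c'}\bigr)-C(L)\kappa^\theta\rho^{c'}.
\]
This is $\gtrsim\rho^{c'}$ if we take $L$ large and then $\kappa$ small.
\end{proof}

\section{Corrugations}\label{sec:corr}

The construction is built from a plane serpentine. Fix a smooth, odd, nondecreasing function $\alpha_0$ with $\alpha_0=\pi/2$ on $[1,\infty)$. For large $s$ put $\ell=2s\int_\R\cos\alpha_0$. Let $\alpha_s$ equal $\alpha_0$ on $[-\ell/2,\ell/2]$, and extend it by $\alpha_s(t+\ell)=-\alpha_s(t)$. Define
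\begin{gather*}
 \Gamma_s(t)=\int_0^t(\cos\alpha_s,\sin\alpha_s),\qquad n_s=(-\sin\alpha_s,\cos\alpha_s),\\
 P_s(t)=\Gamma_s(t)-(t/(2s),0).
\end{gather*}
Then $P_s$ is periodic, $|P_s|\lesssim s$ and $|\alpha_s'|\lesssim1$.

\begin{lemma}\label{lem:plane}
There are $\delta_0,c_1>0$ with the following property for all large $s$. Let $\mu\in\R^2$ satisfy $\mu_1>0$ and $|\mu|\le2/s$, and put $\Psi(t,q)=\Gamma_s(t)+qn_s(t)+t\mu$. Then, for $q,q'\in[0,\delta_0]$,
\begin{align}
 |\Psi(t',q')-\Psi(t,q)|&\ge c_1\bigl(\min\{1,|t'-t|\}+|q'-q|\bigr),\label{plane1}\\
 |\Psi(t',q')+(0,u)-\Psi(t,q)|&\ge c_1(q'-q)\qquad(u\ge0).\label{plane2}
\end{align}
\end{lemma}
\begin{proof}
We have $\partial_t\Psi=(1-q\alpha_s')\Gamma_s'+\mu$ and $\partial_q\Psi=n_s$. Choose $t_*>0$ so that $\alpha_s$ varies by at most $1/10$ on intervals of length $t_*$. On such an interval $D\Psi$ is close to a fixed rotation, which gives \eqref{plane1} for $|t'-t|\le t_*$.

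Let $t'-t\ge t_*$. The horizontal component of $\Gamma_s'+\mu$ is positive. If $|\alpha_s|\le\pi/4$ somewhere in $[t,t']$, this component is at least $1/2$ on a subinterval of length $t_*$. Otherwise the vertical component has constant sign and modulus at least $1/2$. In both cases $|\Psi(t',0)-\Psi(t,0)|\ge t_*/2$. So \eqref{plane1} holds if $\delta_0$ is small.

The horizontal component of $\partial_t\Psi$ is at least $\mu_1$, so $\Psi(\cdot,q)$ parametrizes the graph of a function on $\R$. This function increases with $q$, because $\det D\Psi>0$. For $q'\ge q$, the segment from $\Psi(t,q)$ to $\Psi(t',q')+(0,u)$ therefore meets the curve $\Psi(\cdot,q')$. Now \eqref{plane2} follows from \eqref{plane1}.
\end{proof}

We now superpose serpentines at all scales. Let $d\ge1$, let $a_1,\dots,a_d>b$, and assume that $\varepsilon=\sum_i(a_i-b)<b$. Let $L$ be large. For $k\ge1$ let $i(k)\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$, and put
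\[
 L_k=L^{(a_{i(k)}-b)/\varepsilon},\qquad \lambda_k=L_k^b,\qquad s_k=L_k^{\varepsilon},\qquad r_0=1,\qquad r_k=r_{k-1}/L_k .
\]
Let $S_k$ be the diagonal map of $\R^d$ that multiplies coordinate $i(k)$ by $s_k$ and fixes the others. Put $D_0=I$ and $D_k=\lambda_kS_kD_{k-1}$. With $A_1=\diag(a_1,\dots,a_d)$ we have $r_{k+d}=r_k/L$ and $D_{k+d}=L^{A_1}D_k$. So $D_kr_k^{A_1}$ is periodic in $k$.

Let $e_0,\dots,e_d$ be the standard basis of $\R^{d+1}$, and identify $\R^d$ with the span of $e_1,\dots,e_d$. Let $\iota_k:\R^2\to\R^{d+1}$ send $(1,0)$ to $e_{i(k)}$ and $(0,1)$ to $e_0$. Consider sequences of \emph{phases} $\mathbf t=(t_k)_{k\ge0}$, where $t_0\in\R^d$ and $t_k\in\R$ for $k\ge1$, and sequences of \emph{offsets} $\mathbf q=(q_k)_{k\ge0}$ in $[0,\delta]$. Put $O_0=I$, and let $O_k$ be $O_{k-1}$ times the rotation of the plane $\iota_k\R^2$ by the angle $\alpha_{s_k}(t_k)$. Define
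\[
 \Phi_m(\mathbf t,\mathbf q)=t_0+q_0e_0+\sum_{k=1}^m r_k^b\,O_{k-1}\iota_k\bigl(P_{s_k}(t_k)+q_kn_{s_k}(t_k)\bigr),\qquad\Phi=\lim_{m\to\infty}\Phi_m .
\]
Since $r_k^bs_k=r_{k-1}^bL_k^{\varepsilon-b}$, and since $t_j$ and $q_j$ occur only in terms of index at least $j$, we have
\begin{align}
 |\Phi-\Phi_m|&\le Cr_m^bL_{m+1}^{\varepsilon-b},\label{tail}\\
 |\Phi_m(\mathbf t,\mathbf q)-\Phi_m(\mathbf t',\mathbf q')|&\le C(L)\sum_{j\le m}r_j^b\bigl(|t_j-t_j'|+|q_j-q_j'|\bigr).\label{lip}
\end{align}
The constant in \eqref{tail} does not depend on $L$. For $y\in\R^d$ let $\mathbf t[y]$ be the sequence with entries $t_0+y$ and $t_k+(D_ky)_{i(k)}$.

\begin{lemma}\label{lem:model}
There are $\delta,c_2>0$, depending only on $d$, such that the following holds for large $L$ and all $\mathbf t$. Let $m\ge1$ and $|D_{m-1}y|\le\delta$. Assume that $q_j'=q_j$ for $j\le m-2$ and that $q'_{m-1}\ge q_{m-1}$. Then
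\[
 r_m^{-b}\bigl|\Phi_m(\mathbf t[y],\mathbf q')-\Phi_m(\mathbf t,\mathbf q)\bigr|\ge c_2(q_m'-q_m).
\]
If $q'_{m-1}=q_{m-1}$, the left side is also at least $c_2\min\{1,|D_my|\}$.
\end{lemma}
\begin{proof}
Constants in this proof depend only on $d$. Write $G_k(\xi)=r_k^{-b}\Phi_k(\mathbf t[D_k^{-1}\xi],\mathbf q)$, and regard $O_k$ as a function of $\xi$ in the same way. Omitting the index $k$ from $i,s,\lambda,\iota$, and putting $\hat\xi=\lambda^{-1}S_k^{-1}\xi$, we have
\begin{equation}\label{rec}
 G_k(\xi)=\lambda G_{k-1}(\hat\xi)+O_{k-1}(\hat\xi)\,\iota\,(P_s+q_kn_s)(t_k+\xi_i).
\end{equation}
By induction, the derivative of $O_k$ is $O(1)$. Differentiate \eqref{rec}, and use $O_{k-1}\iota\Gamma_s'=O_ke_i$. This gives
\begin{align*}
 \partial_jG_k-O_ke_j&=(\partial_jG_{k-1}-O_{k-1}e_j)(\hat\xi)+O(s/\lambda)\qquad(j\ne i),\\
 \partial_iG_k-O_ke_i&=s^{-1}\bigl(\partial_iG_{k-1}-\tfrac12O_{k-1}e_i\bigr)(\hat\xi)+O(\delta)+O(s/\lambda).
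\end{align*}
The errors vanish for $k=0$, and each index $j$ occurs as $i(k)$ once in every $d$ steps. Also $s\to\infty$ and $s/\lambda\to0$ as $L\to\infty$. So for large $L$,
\begin{equation}\label{frame}
 |\partial_jG_k-O_ke_j|\lesssim\delta\qquad\text{for all }j,k .
\end{equation}
The same holds for the functions $G_k'$ formed with $\mathbf q'$. Note that $O_k$ does not depend on the offsets.

Now take $k=m$ and $\xi=D_my$, so that $|\hat\xi|\le\delta$. Put
\[
 \zeta=\lambda\hat\xi,\qquad t=t_m,\qquad t'=t+\xi_i=t+s\zeta_i,\qquad u=\lambda(q'_{m-1}-q_{m-1})\ge0,
\]
and let $\Delta=O_{m-1}(0)^{-1}(G'_m(\xi)-G_m(0))$. We must bound $|\Delta|$ from below. We have $G'_{m-1}(0)-G_{m-1}(0)=\lambda^{-1}uO_{m-1}(0)e_0$. On the segment from $0$ to $\hat\xi$ we use \eqref{frame} and the bound $O(|\hat\xi|)$ on the variation of $O_{m-1}$. Then \eqref{rec} yields
\[
 \Delta=\zeta+E+\iota\bigl((P_s+q_m'n_s)(t')-(P_s+q_mn_s)(t)+(0,u)\bigr),\qquad|E|\lesssim\delta|\zeta| .
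\]

Let $\zeta^\perp$ be the part of $\zeta$ orthogonal to $e_i$. Projecting away from $\iota\R^2$ gives $|\zeta^\perp|\le|\Delta|+|E|$. For small $\delta$ it follows that
\begin{equation}\label{perp}
 |\zeta^\perp|\le2|\Delta|+|\zeta_i|,\qquad |E|\lesssim\delta(|\zeta_i|+|\Delta|).
\end{equation}
Hence the component of $E$ in $\iota\R^2$ can be written as $\iota((t'-t)\mu'+E')$, where $|\mu'|<1/(2s)$ and $|E'|\le|\Delta|$. Put $\mu=(1/(2s),0)+\mu'$. By the definition of $P_s$, the component of $\Delta$ in $\iota\R^2$ is the image under $\iota$ of
\[
 \Psi(t',q_m')+(0,u)-\Psi(t,q_m)+E',
\]
with $\Psi$ as in Lemma \ref{lem:plane}. Thus \eqref{plane2} gives $2|\Delta|\ge c_1(q_m'-q_m)$. If $u=0$, then \eqref{plane1} gives $2|\Delta|\ge c_1\min\{1,|\xi_i|\}$. Since $|\xi|\le2|\xi_i|+2|\Delta|$ by \eqref{perp}, the last assertion follows.
\end{proof}

The lemma holds for arbitrary phases. This allows us to treat Jordan blocks of the source as a perturbation.

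\begin{proposition}\label{prop:corr}
Let $U\subset V$ be an invariant subspace with eigenvalues $a_1,\dots,a_d$, where $d\ge1$, and let $\pi:V\to Z=V/U$ be the quotient map. Let $(v,h):Z\to\R_c\times Y$ be a bi-Lipschitz embedding, where $h$ has fibre dimension at most $\sigma<c$. Assume that all eigenvalues of $A$ and of $Y$ exceed $b$, and that
\[
 \sigma+\sum_{i=1}^d(a_i-b)<b .
\]
Then there is $F$ such that $(F,h\circ\pi):X_A\to\R_b^{d+1}\times Y$ is bi-Lipschitz at small scales.
\end{proposition}
\begin{proof}
Choose $b<\theta<\theta'$ below all eigenvalues of $A$ and $Y$. Let $C_0$ be as in Lemma \ref{lem:labels} and $\delta$ as in Lemma \ref{lem:model}. We shall choose $L$ large, and then $\nu$ and $\kappa$ small. Implicit constants may depend on $L$, but not on $\nu$ or $\kappa$.

Let $\bar A$ be the generator on $Z$, and fix an inner product with $\langle\bar Az,z\rangle\ge\theta'|z|^2$. Choose a triangularizing basis of $U$ and a linear complement, so that $V=\R^d\oplus Z$. Let $\pr$ be the projection onto $\R^d$, and put $A_0=A_1\oplus\bar A$. By rescaling the basis of $U$ we can achieve $\|A-A_0\|\le\nu$, without changing anything on $Z$. Define $\rho_A$ by $|\rho_A(x)^{-A}x|=1$. For small $\nu$ and $u\lesssim1$, Duhamel's formula gives
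\begin{equation}\label{duh}
 \|u^A\|\lesssim u^\theta,\qquad\|u^A-u^{A_0}\|\lesssim\nu u^\theta .
\end{equation}

Let $p_j$ be the function on $Z$ given by Lemma \ref{lem:labels} for $(r,R)=(r_{j+1},r_j)$. Define $F(x)=\Phi(\mathbf t(x),\mathbf q(x))$, where
\[
 t_0(x)=\pr x,\qquad t_j(x)=\bigl(D_jr_j^{A_1}\pr(r_j^{-A}x)\bigr)_{i(j)},\qquad q_j(x)=\delta p_j(\pi x).
\]
Let $\rho=\rho_A(x'-x)$ be small. If $\rho\lesssim r_j$, then $t_j$ and $q_j$ change by $\lesssim(\rho/r_j)^\theta$ between $x$ and $x'$. So \eqref{tail} and \eqref{lip}, with $r_m\asymp\rho$, give $|F(x')-F(x)|\lesssim\rho^b$.

For the lower bound, put $z=\pi x$ and $z'=\pi x'$. We may assume that $v(z)\le v(z')$ and $\rho(h(z)-h(z'))\le\kappa\rho$. Let $e=\rho^{-A}(x'-x)$, which is a unit vector, and let $y=\rho^{A_1}\pr e$. Then $(y,z'-z)=\rho^{A_0}e$. Define $k$ by $r_{k+1}<\rho(z'-z)\le r_k$, and let $l$ be the least index with $|D_ly|>\delta$. One of these may be infinite. The index $m=\min\{k,l\}$ satisfies $r_m\asymp\rho$ and, since $\rho$ is small, $m\ge1$.

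For $j\le m$, the phase $t_j(x')$ differs from the $j$-th entry of $\mathbf t(x)[y]$ by $\lesssim\nu(\rho/r_j)^\theta$. This is \eqref{duh} with $u=\rho/r_j$. By Lemma \ref{lem:labels}(b), there are $q_j^*\in[q_j(x),\delta]$, for $j\le m$, with $|q_j(x')-q_j^*|\lesssim\kappa^\theta(\rho/r_j)^\theta$. For large $L$ they satisfy
\[
 q_j^*=q_j(x)\quad(j\le k-2),\qquad q_k^*-q_k(x)\ge\delta C_0^{-1}L_{k+1}^{-\sigma}\quad(\text{if }m=k).
\]
We apply the first assertion of Lemma \ref{lem:model} if $m=k$, and the second if $m=l<k$. In both cases
\[
 \bigl|\Phi_m(\mathbf t(x)[y],\mathbf q^*)-\Phi_m(\mathbf t(x),\mathbf q(x))\bigr|\ge c_2\delta C_0^{-1}L_{m+1}^{-\sigma}r_m^b .
\]
With \eqref{tail} and \eqref{lip} we conclude that
\[
 |F(x')-F(x)|\ge r_m^b\bigl(c_2\delta C_0^{-1}L_{m+1}^{-\sigma}-2CL_{m+1}^{\varepsilon-b}\bigr)-C(L)(\nu+\kappa^\theta)\rho^b .
\]
Since $\sigma+\varepsilon<b$, the bracket is positive for large $L$, and it takes only finitely many values. For small $\nu$ and $\kappa$ the right side is $\gtrsim\rho^b$.
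\end{proof}

\section{Characterizing embeddability}\label{sec:char}

We first construct maps that are bi-Lipschitz along a given invariant subspace.

\begin{definition}
A Lipschitz map $g:X_A\to X_B$ is {\bf subcritical} if it sends cosets of $V_{\le t}$ into cosets of $W_{<t}$, for every $t$. It {\bf separates} an invariant subspace $K\subset V$ if $\rho(g(x)-g(y))\gtrsim\rho(x-y)$ whenever $x-y\in K$.
\end{definition}

Equivalently, $g$ is subcritical if each $W_t$-component is constant on the cosets of $V_{\le t}$. By Lemma \ref{lem:flag}, a subcritical map followed by a Lipschitz map is subcritical.

The next lemma treats the case of one spare coordinate.

\begin{lemma}\label{lem:core}
Let $K\subset V$ be invariant, with eigenvalues $a_1,\dots,a_p$ and quotient map $\pi_K$. Suppose that $1<c\le b_i<a_i$ for all $i$, and that $\sum_i(a_i-b_i)<\sigma<c$. Then there are subcritical maps $v:X_A\to\R_c$ and $h:X_A\to\prod_i\R_{b_i}$ such that $(v,h,\pi_K)$ is a bi-Lipschitz embedding and $(h,\pi_K)$ has fibre dimension at most $\sigma$. In particular, $(v,h)$ separates $K$.
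\end{lemma}
\begin{proof}
We use induction on $p$. For $p=0$ take $v=0$. Let $p\ge1$. Sorting both lists preserves the hypotheses, so assume that they are nondecreasing. Let $b=b_1$ occur exactly $d$ times. We have $K\subset V_{>b}$, and $\pi_K$ records the $V_{\le b}$-component. It therefore suffices to construct the maps on $V_{>b}$ and compose them with the projection. So assume that $V=V_{>b}$.

Choose an invariant subspace $U\subset K$ with eigenvalues $a_1,\dots,a_d$. Choose $\sigma'>\sum_{i>d}(a_i-b_i)$ with $\sigma'+\sum_{i\le d}(a_i-b)<\sigma$. The induction hypothesis for $K/U\subset V/U$ and $\sigma'$ gives maps $v',h'$. The map $H=(h',\pi_K)$ takes values in a space whose eigenvalues all exceed $b$. Proposition \ref{prop:corr} gives functions $F_0,\dots,F_d:X_A\to\R_b$ such that $(F_0,\dots,F_d,H)$ is bi-Lipschitz. Here and below we pass from small scales to all scales by Remark \ref{rem:small}(c).

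As a map on $V$, $H$ has fibre dimension at most $\sigma'+a_1+\dots+a_d$. Apply Lemma \ref{lem:generic} successively to $F_1,\dots,F_d$. Before each application, the bound on the fibre dimension exceeds $b$. Small perturbations keep the whole map bi-Lipschitz, and in the end $(F_1,\dots,F_d,H)$ has fibre dimension at most $\sigma$.

Put $h=(F_1,\dots,F_d,h')$. If $c=b$, take $v=F_0$. If $c<b$, use Corollary \ref{cor:room} to replace $F_0$ by a function $v$ with values in $\R_c$. The new coordinates are subcritical because $V_{\le b}=0$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $K\subset V$ be invariant, with eigenvalues $a_1\le\dots\le a_p$, where $p\ge1$. Let $1<b_1\le\dots\le b_m$ satisfy
\[
 a_1+\dots+a_i<\sum_{b_j<a_i}b_j\qquad(1\le i\le p).
\]
Then there is a subcritical map $X_A\to\prod_j\R_{b_j}$ that separates $K$.
\end{lemma}
\begin{proof}
Let $n_i=\#\{j:b_j<a_i\}$. Put $j(p)=n_p$ and $j(i)=\min\{n_i,j(i+1)-1\}$. Downward induction shows that
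\begin{equation}\label{hall}
 a_1+\dots+a_i<b_1+\dots+b_{j(i)},
\end{equation}
and in particular that $j(i)\ge1$. Indeed, if $j(i)=n_i$ this is the hypothesis. Otherwise subtract $a_{i+1}>b_{j(i+1)}$ from the inequality for $i+1$.

Call the indices other than $j(1),\dots,j(p)$ \emph{spare}, and put $\varepsilon_i=a_i-b_{j(i)}>0$. By \eqref{hall}, $\varepsilon_1+\dots+\varepsilon_i$ is less than the sum of the $b_j$ over the spare indices $j<j(i)$. In particular, $1$ is spare. So we can write $\varepsilon_i=\sum_j\varepsilon_{ij}$, summed over the spare $j<j(i)$, with
\[
 \varepsilon_{ij}\ge0,\qquad\varepsilon_{i1}>0,\qquad\sum_i\varepsilon_{ij}<b_j .
\]
To do so, assign a very small part of each $\varepsilon_i$ to the index $1$. Then fill the spare indices in increasing order, almost to capacity, with the remainders of $\varepsilon_1,\varepsilon_2,\dots$ in turn.

Lemma \ref{lem:core} with $c=b_1$ gives a subcritical map into $\R_{b_1}\times\prod_i\R_{a_i-\varepsilon_{i1}}$ that separates $K$. Now take the other spare indices $j$ in turn. Apply Lemma \ref{lem:core}, with $c=b_j$ and with the whole space in place of $K$, to the product of the current lines having $\varepsilon_{ij}>0$. This adds the factor $\R_{b_j}$ and lowers the exponent of line $i$ by $\varepsilon_{ij}$. The lemma applies because this exponent stays at least $b_{j(i)}\ge b_j$. At the end, line $i$ has exponent $b_{j(i)}$. The composition of all these maps is the required map.
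\end{proof}

Subcritical maps can be adapted to any Jordan structure of the target.

\begin{lemma}\label{lem:jordan}
Let $W_0\subset W$ be invariant, with quotient map $\pi$. Let $B_0$ be diagonal, with the same eigenvalues and multiplicities as the generator $\bar B$ on $W/W_0$. If a subcritical map $g:X_A\to X_{B_0}$ separates $K$, then there is a Lipschitz map $G:X_A\to X_B$ such that $\pi\circ G$ separates $K$.
\end{lemma}
\begin{proof}
Take $\phi\in C_c^\infty(V)$ with integral $1$. For $k\in\mathbb Z$ put
\[
 \phi_k(x)=2^{k\tr A}\phi(2^{kA}x),\qquad Q_k=2^{kB_0}(g*\phi_k-g*\phi_{k-1}).
\]
The functions $Q_k\circ2^{-kA}$ and their gradients are uniformly bounded. The component $Q_{k,t}$ for the eigenvalue $t$ depends only on the $V_{>t}$-component of the argument. So by \eqref{euclid} there is $\gamma>0$ such that, with $r=\rho(x-y)$,
\begin{equation}\label{eq:Q}
 |Q_{k,t}(x)-Q_{k,t}(y)|\lesssim\min\{1,(2^kr)^{t+\gamma}\}.
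\end{equation}
The same reasoning shows that the increments of $g*\phi_k$ tend to $0$ as $k\to-\infty$. Hence $g(x)-g(y)=\sum_k2^{-kB_0}(Q_k(x)-Q_k(y))$.

Identify $W/W_0$ with the target of $g$ so that $\bar B=B_0+N$, where $N$ is nilpotent and commutes with $B_0$. Rescaling a Jordan basis makes $\|N\|$ as small as we wish. Let $\iota$ be a linear section of $\pi$ that respects the generalized eigenspaces, and put
\[
 G(x)=\sum_{k\in\mathbb Z}2^{-kB}\iota\bigl(Q_k(x)-Q_k(0)\bigr).
\]
Then $r^{-B}(G(x)-G(y))=\sum_k(2^kr)^{-B}\iota(Q_k(x)-Q_k(y))$. By \eqref{eq:Q}, the terms are dominated by $(1+|\ln u|)^{\dim W}\sum_t\min\{u^{-t},u^\gamma\}$ at $u=2^kr$. So the sum is bounded, and $G$ is Lipschitz. The same domination gives
\[
 \bigl|r^{-\bar B}\pi(G(x)-G(y))-r^{-B_0}(g(x)-g(y))\bigr|\lesssim\|N\| .
\]
For $0\ne x-y\in K$, the second vector is bounded away from zero. If $\|N\|$ is small, so is the first.
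\end{proof}

We are ready for the two main results.

\begin{theorem}\label{thm:bilip}
Let $A$ and $B$ be generators. There is a bi-Lipschitz embedding $X_A\to X_B$ if and only if
\[
 \tr A_{<t}+t\,\df_t(A,B)<\tr B_{<t}
\]
for every eigenvalue $t$ of $A$ with $\df_t(A,B)>0$.
\end{theorem}
\begin{proof}
Necessity is Proposition \ref{prop:nec}. For sufficiency, let $T:V\to W$ be an intertwiner that has maximal rank on each $V_t$. Put $K=\ker T$ and $W_0=TV$. If $K=0$, then $T$ is an embedding. Otherwise let $t$ be an eigenvalue of $A|_K$, so that $\df_t(A,B)=\dim K_t>0$. Subtracting $\tr(B|_{W_0})_{<t}$ from both sides of the hypothesis gives
\[
 \tr(A|_K)_{\le t}<\tr\bar B_{<t},
\]
where $\bar B$ acts on $W/W_0$. By Lemmas \ref{lem:chain} and \ref{lem:jordan}, there is a Lipschitz map $G:X_A\to X_B$ such that $\pi\circ G$ separates $K$.

The map $f=T+\kappa G$ is Lipschitz. Let $\Sigma=\{e:\rho_A(e)=1\}$. For $e\in\Sigma$ we have
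\[
 r^{-B}\bigl(f(x+r^Ae)-f(x)\bigr)=Te+\kappa G_{x,r}(e).
\]
The maps $G_{x,r}$ are uniformly bounded and equicontinuous on $\Sigma$. So $|\pi G_{x,r}(e)|\ge c>0$ on a neighbourhood of $K\cap\Sigma$ that is independent of $x$ and $r$. Since $\pi T=0$, the right side is bounded away from zero on this neighbourhood, for each $\kappa>0$. On the rest of $\Sigma$ the vector $Te$ is bounded away from zero, and it dominates when $\kappa$ is small. Hence $f$ is bi-Lipschitz.
\end{proof}

\begin{theorem}\label{thm:qi}
For generators $A$ and $B$, the following are equivalent.
\begin{enumerate}
\item[(a)] $G_A$ embeds quasi-isometrically into $G_B$.
\item[(b)] $X_A$ embeds quasisymmetrically into $X_B$.
\item[(c)] $sA\preceq B$ for some $s>0$.
\item[(d)] $X_{sA}$ has a bi-Lipschitz embedding into $X_B$ for some $s>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{lem:boundary} gives (a)$\Rightarrow$(b) and (d)$\Rightarrow$(a). Proposition \ref{prop:qs} gives (b)$\Rightarrow$(c), and Theorem \ref{thm:bilip} gives (c)$\Rightarrow$(d).
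\end{proof}

In particular, whenever a quasi-isometric embedding exists, there is one that maps each horosphere $V\times\{u\}$ into a horosphere of the same kind.

\begin{corollary}\label{cor:hyp}
Let $B$ have eigenvalues $b_1\le\dots\le b_m$. Then $\mathbb H^{n+1}$ embeds quasi-isometrically into $G_B$ if and only if
\[
 b_1+\dots+b_j>nb_j\qquad\text{for some }j,
\]
or $W_{b_1}$ has dimension $n$ and $B$ is scalar on it.
\end{corollary}
\begin{proof}
If the inequality holds, then $sI_n\preceq B$ for $s$ slightly larger than $b_j$. In the second case, $b_1I_n$ has no defect.

Conversely, let $sI_n\preceq B$. The defect is $\max\{n-g,0\}$, where $g=\dim\ker(B-s)$. If $g<n$, then $s(n-g)<\tr B_{<s}$, so $sn<\tr B_{\le s}$. If $g\ge n$, then also $sn<\tr B_{\le s}$, unless $s=b_1$ and $\dim W_s=g=n$. When $sn<\tr B_{\le s}$, take the last $j$ with $b_j\le s$.
\end{proof}

\begin{remark}
\begin{enumerate}
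\item[(a)] For $B=\diag(b_1,b_2,b_3)$ with $b_1\le b_2\le b_3$, the group $G_B$ contains a quasi-isometric copy of $\mathbb H^3$ exactly when $b_1=b_2$ or $b_3<b_1+b_2$. Thus $B=\diag(1,2,100)$ admits no such copy, although $\partial G_B$ has larger dimension than the $2$-sphere and has conformal dimension $103$.
\item[(b)] Jordan blocks matter in positive codimension too. Let $J_2(t)$ be the $2\times2$ Jordan block with eigenvalue $t$. Then $\mathbb H^3$ embeds into $G_B$ for $B=J_2(1)\oplus(b)$ exactly when $b<2$, whereas it embeds for every $b$ when $B=\diag(1,1,b)$. Similarly, for $0<b<2$ the plane $\R_2\times\R_2$ has a bi-Lipschitz embedding into $X_B$ with $B=bI_2\oplus J_2(2)$ exactly when $b>1$.
\end{enumerate}
\end{remark}

\begin{remark}
Given the Jordan forms, condition (c) of Theorem \ref{thm:qi} is decided by finitely many comparisons. For each quotient $s_0=b/a$ of an eigenvalue of $B$ by an eigenvalue of $A$, test
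\begin{itemize}
\item whether $s_0A\preceq B$;
\item whether $s_0\tr A_{\le t}<\tr B_{\le s_0t}$ for all eigenvalues $t$ of $A$.
\end{itemize}
An embedding exists if and only if one of these tests succeeds. Indeed, the second test says that $sA\preceq B$ for all $s$ slightly larger than $s_0$. Conversely, if $sA\preceq B$ and $s$ is not such a quotient, then the second test succeeds for the largest quotient below $s$.
\end{remark}

\end{document}
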